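\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathcal B}
\newcommand{\RS}{\mathcal R}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fp}{\hfill$\Box$\medskip}

\title[Strong asymptotics of Hermite--Pad\'e polynomials]{Strong asymptotics of Hermite--Pad\'e polynomials. Case of algebraic branch points in arbitrary position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J. Nuttall conjectured that the Hermite--Pad\'e polynomials of $m$ multivalued functions are described asymptotically by a scalar boundary value problem on some $(m+1)$-sheeted Riemann surface. We construct the surface and prove such formulas, for both types and all large indices on a ray, for every linearly independent system of functions with finitely many branch points, all of them algebraic. The functions may have infinitely many branches, and neither positivity nor general position is assumed. As applications, we bound the defect and the number of spurious zeros by constants and obtain a theorem of Markov--Stieltjes type.
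\end{abstract}

\maketitle

{\it A.M.S. Subject Classification.} Primary: 41A21, 30E10; Secondary: 42C05, 58E20.

\section{Introduction}

Fidalgo Prieto and L\'opez Lagomasino \cite{FL1,FL2} proved that Nikishin systems are perfect, located the zeros of their Hermite--Pad\'e polynomials, and deduced the convergence of the approximants. Their arguments count sign changes on the real line. For complex branch points all three conclusions can fail, even for a single function. We show that they fail only by a bounded amount. This will follow from a strong asymptotic formula.

\subsection{Perfect systems}
Let $f_1,\dots,f_m$ be holomorphic at $\infty$ and put ${\bf f}=(1,f_1,\dots,f_m)$. Fix positive integers $k_1,\dots,k_m$ with sum $|{\bf k}|$, and consider the multi-indices $n{\bf k}$, $n\in\mathbb N$. A \emph{type I vector} is a nonzero vector of polynomials ${\bf a}_n=(a_{n,0},\dots,a_{n,m})$ with
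\[
\deg a_{n,j}\le nk_j-1\quad(1\le j\le m),\qquad {\bf f}\cdot{\bf a}_n=O(z^{-n|{\bf k}|}).
\]
A \emph{type II vector} is a nonzero vector of polynomials ${\bf q}_n=(Q_n,P_{n,1},\dots,P_{n,m})$ with
\[
\deg Q_n\le n|{\bf k}|,\qquad Q_nf_j-P_{n,j}=O(z^{-nk_j-1})\quad(1\le j\le m).
\]
Both exist by linear algebra. A system is perfect in the sense of Mahler \cite{Ma} when the degrees are maximal for every multi-index. In that case the type I form has no excess of vanishing. For general solutions of linear differential equations the excess is known to be $o(n)$ \cite{CC,Os}. Shidlovskii's lemma bounds it by a constant, but needs the $\C(z)$-span of the functions to be closed under differentiation.

\subsection{Nuttall's conjecture}
Nuttall \cite{Nu} conjectured that the main term of ${\bf a}_n$ and ${\bf q}_n$ solves a scalar boundary value problem on an $(m+1)$-sheeted surface, which he identified in special cases.

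For $m=1$ the surface and the $n$-th root asymptotics are due to Stahl \cite{St}. Strong asymptotics were obtained by Aptekarev and Yattselev \cite{AY} for branch points in general position. For $m\ge2$ there are strong asymptotics for Angelesco and Nikishin systems \cite{Ap1,Ap2}, for Markov systems generated by graphs \cite{AL}, and for certain pairs of functions with two branch points each \cite{AKV,AVY}. The paper \cite{KPSC} treats functions that are meromorphic on a given $(m+1)$-sheeted surface. In these works the surface is given in advance or is found from the special form of the system. We consider the following class.

\begin{defi}
A germ $f$ at $\infty$ belongs to $\mathcal A$ if there is a finite set $E\subset\overline\C$ such that $f$ continues meromorphically along every path in $\overline\C\setminus E$, and near each point of $E$ every branch is a convergent Puiseux series with finitely many negative powers.
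\end{defi}

The class $\mathcal A$ is a field. It contains the algebraic functions, the Abelian integrals without logarithmic points, and the solutions of Fuchsian equations whose local monodromies have finite order. An example is ${}_2F_1(a,b;c;1/z)$ with $c,\ a-b,\ c-a-b\in\mathbb Q\setminus\mathbb Z$. The global monodromy is unrestricted.

\begin{defi}
A {\bf Nuttall surface} for ${\bf k}$ is a compact connected Riemann surface $\RS$ with an $(m+1)$-sheeted projection $\pi:\RS\to\overline\C$ and a function $u$, harmonic off $\pi^{-1}(\infty)$, whose branches at $\infty$ are $\kappa_j\log|z|+O(1)$, where
\[
(\kappa_0,\dots,\kappa_m)=(-|{\bf k}|,k_1,\dots,k_m).
\]
\end{defi}

Label the points over $z$ so that $u(z^{(0)})\le\dots\le u(z^{(m)})$. The set $\Gamma$ where two of these values coincide is a finite union of analytic arcs. Let $\Omega$ be the unbounded component of $\{z\in\C:u(z^{(0)})<u(z^{(1)})\}$.

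Let $g$ be a multivalued analytic function on $\RS$ with $\re g=u$. For an effective divisor $\Delta$ and $n\in\mathbb Z$, let $L_n(\Delta)$ be the space of meromorphic functions $\chi$ on $\RS$ such that the divisor of $\chi e^{-ng}$ is $\ge-\Delta$. Its dimension is at most $\deg\Delta+1$. A sequence $\chi_n\in L_n(\Delta)$ is \emph{normalized} if the maximum of $|\chi_n|e^{-nu}$ on a fixed closed disc away from $\Delta$ and $\pi^{-1}(\infty)$ stays between two positive constants. On compact sets away from those points one then has
\[
|\chi_n(\zeta)|\asymp e^{nu(\zeta)}\prod_{l=1}^{\deg\Delta}\operatorname{dist}(\zeta,\zeta_{n,l}),
\]
where the $\zeta_{n,l}$ are the free zeros of $\chi_n$.

\subsection{Statement of the main results}
Throughout, $f_1,\dots,f_m\in\mathcal A$, and $1,f_1,\dots,f_m$ are linearly independent over $\C(z)$.

\begin{teo}\label{main}
There exist a Nuttall surface $(\RS,u)$, a finite set $\Sigma\ni\infty$, an effective divisor $\Delta$ lying over $\Sigma$, and a cover of $\overline\C\setminus\Sigma$ by discs $O$, each with the $m+1$ branches $s_0,\dots,s_m:O\to\RS$ of $\pi^{-1}$ and an invertible holomorphic matrix $S$ on $O$, with the following property. Let $S_j$ be the rows of $S$ and $S_j^*$ the columns of $S^{-1}$. For any type I and type II vectors, multiplied by suitable constants, there are normalized sequences $\chi_n\in L_n(\Delta)$ and $\chi_n^*\in L_{-n}(\Delta)$ such that, as $n\to\infty$,
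\begin{align}
S_j\cdot{\bf a}_n&=\chi_n(s_j)+o\big(e^{nu(s_j)}\big),\label{I}\\
{\bf q}_n\cdot S_j^*&=\chi_n^*(s_j)+o\big(e^{-nu(s_j)}\big),\qquad j=0,\dots,m,\label{II}
\end{align}
uniformly on each $O$. The vector ${\bf f}$ extends meromorphically to $\Omega$, and there the row of $S$ corresponding to $z^{(0)}$ is a scalar multiple of ${\bf f}$.
\end{teo}

The matrix $S$ plays the role of the Szeg\H o function and does not depend on $n$. The formulas hold on $\Gamma\setminus\Sigma$ as well. We record three consequences.

\begin{cor}\label{defect}
There is a constant $C$ such that, for all $n$ and all type I and type II vectors, ${\bf f}\cdot{\bf a}_n$ vanishes at $\infty$ to order at most $n|{\bf k}|+C$, and $\deg Q_n\ge n|{\bf k}|-C$.
\end{cor}

\begin{cor}\label{zeros}
There is a number $N$ such that, for every compact set $\mathcal K\subset\C\setminus\Gamma$ and all large $n$, each of the polynomials $a_{n,j}$, $Q_n$, $P_{n,j}$ has at most $N$ zeros in $\mathcal K$.
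\end{cor}

\begin{cor}\label{conv}
For every compact set $\mathcal K\subset\Omega\setminus\Sigma$ and all large $n$ there are at most $N$ zeros $z_{n,l}$ of $Q_n$ such that
\[
\Big|f_j(z)-\frac{P_{n,j}(z)}{Q_n(z)}\Big|\le C_{\mathcal K}\,
\frac{e^{-n(u(z^{(1)})-u(z^{(0)}))}}{\prod_l|z-z_{n,l}|},\qquad z\in\mathcal K,\quad 1\le j\le m .
\]
\end{cor}

Some things are not claimed. Theorem \ref{main} places the main term in a space of bounded dimension but does not single out the free zeros of $\chi_n$. In the situations of \cite{AY,AVY} these are given by Jacobi inversion. The constants depend on ${\bf k}$. Logarithmic branch points and irrational exponents are not covered.

The surface comes from a harmonic map into a Euclidean building. The main difficulty lies at the singular points of this map. There many arcs of $\Gamma$ may meet with different orders, while the branches of ${\bf f}$ collide at different rates, and no local parametrix is known. We prove a maximum principle with bounded loss at such points (Proposition \ref{key}). It rests on a second harmonic map, into the building over the field of Laurent series.

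Several ideas are borrowed. Harmonic maps to trees and buildings were related to quadratic differentials by Wolf \cite{Wo} and to WKB asymptotics in \cite{KNPS}. Lemma \ref{split} is a variant of the non-critical paths of \cite{KNPS}. The alternative between a bounded solution and a subobject follows the pattern of \cite{Si}. Stokes data and their local splitting are classical \cite{Sa}. The use of the maximum principle in place of orthogonality appears in \cite{Su}.

\section{Auxiliary results}

The letters $C,c$ denote positive constants which do not depend on the large parameters $n,L,T$.

Let $\K$ be the field of germs of meromorphic functions at $t=0$, with the valuation $\ord$. Let $V$ be an $r$-dimensional space over $\K$, or over any field with the trivial valuation ($\ord a=0$ for $a\neq0$). A \emph{gauge} on $V$ is a function of the form
\[
\xi\Big(\sum a_ie_i\Big)=\max_i(\xi_i-\ord a_i).
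\]
The basis $e$ is said to be \emph{adapted} to $\xi$, and the real numbers $\xi_i$ are the \emph{weights}. A gauge induces gauges on duals and on tensor and exterior powers. We use these standard facts about the set $\B(V)$ of gauges (see \cite{Pa}).

\begin{itemize}
\item[(G1)] Two gauges have a common adapted basis. With the Euclidean distance $d$ between their weights, $\B(V)$ is a complete CAT(0) space and a Euclidean building. For $v\ne0$ in an exterior power of $V$ or $V^*$, the function $\xi\mapsto\xi(v)$ is convex and Lipschitz.
\item[(G2)] If $V=\bigoplus V_c$, the \emph{split} gauges $\bigoplus\xi_c$ form a convex set isometric to $\prod\B(V_c)$.
\item[(G3)] Over $\K$, choose a basis $b$ adapted to $\xi$ whose weights are equal or incongruent modulo $\mathbb Z$. Let $W_w$ be the $\C$-span of the $b_i$ of weight $w$. For small $\eta\in\prod\B(W_w)$, let $\xi+\eta$ be obtained by joining adapted bases of the $\eta_w$ and adding $w$ to their weights. This is an isometry onto a neighborhood of $\xi$. A linear map fixing $\xi$ has matrix $\bar\gamma+R$ in the basis $b$, where $\bar\gamma$ is constant and preserves each $W_w$, and $\ord R_{ij}>\xi_j-\xi_i$. It acts on this neighborhood through $\bar\gamma$.
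\end{itemize}

A map from a Riemann surface to $\B(V)$ is \emph{harmonic} if it locally minimizes energy. We need the following results.

\begin{itemize}
\item[(H1)] On a compact bordered surface, the Dirichlet problem with Lipschitz boundary values has a unique solution, continuous up to the boundary. This also holds for equivariant maps \cite{KS,Se}.
\item[(H2)] A continuous convex function of a harmonic map, or of a pair of them, is subharmonic \cite{Fu}. The Laplacian of $d^2(U,\xi)$ is at least $2|\nabla U|^2$. The Lipschitz constant of $U$ on half of the unit disc is at most $C$ times the square root of its energy on the disc \cite{GS,KS}, hence also at most $C$ times its oscillation.
\item[(H3)] Call a point \emph{regular} if some neighborhood is mapped into one apartment. The other points form a closed set of Hausdorff codimension two. This is due to Gromov and Schoen \cite{GS} for locally finite buildings, and to Breiner, Dees and Mese \cite[Theorem 1.1]{BDM} in general.
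\end{itemize}

Near a regular point, $U$ has a fixed adapted basis and harmonic weights $w_i$. The unordered collection of forms $\partial w_i$ does not depend on the basis. Their symmetric functions are holomorphic and locally bounded, so by (H3) and Painlev\'e's theorem they are holomorphic everywhere. We call the $\partial w_i$ the \emph{forms of $U$}.

Let $X$ be a compact Riemann surface with a finite nonempty set removed. Delete coordinate discs $|t|<e^{-T}$ about the punctures to get $X_T$. Suppose that $\pi_1(X)$ acts on $V$ by semilinear maps preserving the valuation. Let $M$ be an equivariant, locally Lipschitz map from the universal cover to $\B(V)$, harmonic outside $X_{T_0}$. Let $U_T$ solve the Dirichlet problem on $X_T$ with boundary values $M$, and put $D_T=\max d(M,U_T)$.

\begin{lemma}\label{exist}
{\rm a)} Let $\psi$ be an invariant, Lipschitz, convex function on $\B(V)^2$ which vanishes on the diagonal. If $s_T=\psi(M,U_T)\ge-C$, then $\max s_T-s_T$ is bounded in $L^1_{\rm loc}$.

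{\rm b)} On compact sets, $U_T$ has Lipschitz constant $O(1+\sqrt{D_T})$.

{\rm c)} If $D_T\not\to\infty$, there is an equivariant harmonic map $U$ with $d(U,M)$ bounded.
\end{lemma}

\pf a) The function $s_T$ is subharmonic outside $X_{T_0}$ and vanishes on $\partial X_T$. So it comes within $C$ of its maximum somewhere on $X_{T_0}$. On a fixed $X_R$ it differs boundedly from the subharmonic function $\psi(U_R,U_T)$. Subharmonic functions which are $\le C$, and are $\ge-C$ somewhere on a fixed compact set, are bounded in $L^1_{\rm loc}$.

b) By a) with $\psi=d$, the function $d^2(U_T,\xi)-D_T^2$ is $O(1+D_T)$ in $L^1_{\rm loc}$ for fixed $\xi$. Integrate it against the Laplacian of a cutoff and use (H2).

c) Take a sequence along which $D_T$ is bounded, and limits along a free ultrafilter. Let $U(\zeta)$ be the point $\xi$ minimizing $\lim d(\xi,U_T(\zeta))$, and let $\delta(\zeta)$ be the minimum. This point is the projection of $\lim U_T(\zeta)$ onto $\B(V)$ inside its ultrapower. Hence $U$ is equivariant, locally Lipschitz, and at bounded distance from $M$.

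On a disc let $U'$ be harmonic with boundary values $U$. Then $\lim d(U',U_T)$ is subharmonic, is $\ge\delta$, and equals $\delta$ on the boundary. So $\delta$ is a bounded subharmonic function on $X$, hence constant. Then $\lim d(U',U_T)\le\delta$, which forces $U'=U$. \fp

Let $\varphi_1,\dots,\varphi_r$ be holomorphic at $t=0$, with $\varphi_i(0)$ real. A direction $\theta=\arg t$ is \emph{generic} if $\re(ce^{i\alpha\theta})\ne0$ for the leading term $ct^\alpha$ of each nonzero difference $\varphi_i-\varphi_j$. Take generic directions $\theta_s$, $s\in\mathbb Z$, increasing, with $\theta_{s+\nu}=\theta_s+2\pi$. \emph{Sector $s$} is a slight enlargement of $\theta_s\le\theta\le\theta_{s+1}$, of small radius. Sectors are chosen so that each nonzero $\re(\varphi_i-\varphi_j)$ has modulus $\ge c|t|^\alpha$ on their overlaps.

\begin{lemma}\label{sector}
Let the valuation be trivial. Let $\eta$ be a bounded harmonic map from the universal cover of a punctured disc to $\B(V)$, equivariant under a semilinear map $\gamma$. After a substitution $t\mapsto t^N$, there are $\varphi_i$, $\theta_s$ as above and bases $e^s$, with $e^{s+\nu}=\gamma e^s$, such that on sector $s$ the basis $e^s$ is adapted to $\eta$ with weights $\re\varphi_i$.
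\end{lemma}

\pf By (H2) the forms of $\eta$ are $O(|dt/t|)$. After the substitution they are single-valued, with at most simple poles. Near a regular point the weights are real parts of primitives of these forms, up to a factor $2$. This persists everywhere, because the symmetric functions of the weights are real analytic on the regular set, which is connected and dense. Boundedness on the universal cover excludes residues. So the weights are $\re\varphi_i$.

Choose sectors so narrow and small that each nonzero $\re(\varphi_i-\varphi_j)$ vanishes at most once on each circular arc of a sector. Off these zero curves the flag defined by $\eta$ is locally constant, and each complementary region meets every arc. It is therefore enough to find a basis adapted along one arc. By (H3) we may take an arc of regular points.

Suppose that $e$ is adapted along the arc up to a point $\theta'$ off the zero curves, and $e'$ is adapted on the next piece. Then $e'=ge$, where $g_{ij}\ne0$ only if $\re\varphi_j\le\re\varphi_i$ at $\theta'$. Divide these pairs $(i,j)$ into those for which the inequality has held from the start of the arc, and the rest. For the rest it holds until the end of the arc. Gaussian elimination gives $g=g_2g_1$, with $g_1$ supported on the first set and $g_2-1$ on the second. The basis $g_1e=g_2^{-1}e'$ is adapted on both pieces. Finitely many steps cover the arc. \fp

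\begin{defi}
A {\bf Stokes datum} consists of $V$ over $\K$, a map $\gamma\in GL(V)$, exponents $\varphi_i$, directions $\theta_s$, and bases $e^s$ with $e^{s+\nu}=\gamma e^s$, such that
\[
e^s_i=\sum_jg^s_{ij}e^{s-1}_j,\qquad g^s_{ij}=0\ \text{ unless }\re\varphi_j\le\re\varphi_i\text{ near the ray }\theta_s .
\]
It is \emph{constant} if the $g^s$ are constant, and \emph{pure of degree} $\alpha\ge1$ if $\varphi_i=c_it^\alpha$.
\end{defi}

The relations $X^s=g^s(t)X^{s-1}$ define a holomorphic bundle on a punctured disc. For $v=\sum a_ie_i^s$ we write $X(v)=\sum a_i(t)X^s_i$. Put $x=\log(1/|t|)$, $\lambda=\log n$, and
\[
\|X\|_n=\max_i|X_i^s|\,e^{-n\re\varphi_i}.
\]
Changing $s$ on an overlap alters this by a factor $e^{O(x)}$. A continuous family $N$ of norms on the fibers is \emph{subharmonic} if $\log N(X)$ is subharmonic for all local holomorphic sections $X$.

The datum is \emph{tame on} intervals $J_n$ if, for all large real $n$, there is a subharmonic norm $N_n$ over $\{x\in J_n\}$ with
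\[
\big|\log N_n(X)-\log\|X\|_n\big|\le Cx .
\]
It is \emph{tame} if one can take $J_n=[x_0,\infty)$. The rest of this section proves

\begin{pro}\label{key}
Every Stokes datum is tame.
\end{pro}

We first explain how norms are glued. Let finitely many open sets $O_a$ cover the cylinder $\{x\in J\}$ and carry subharmonic norms $N_a$. Suppose that smooth functions $\beta_a$ are such that, near each boundary point of $O_a$, the norm $N_ae^{\beta_a}$ is smaller than some $N_be^{\beta_b}$. Suppose also that their Laplacians are bounded in modulus by $\mu(x)$, where $\int_J\mu\le C$. Take $h''=\mu$ with $h(x_*)=h'(x_*)=0$. Then
\[
e^{h(x)}\max_aN_ae^{\beta_a}
\]
is a subharmonic norm, and $0\le h\le C|x-x_*|$. We use this in three situations.
\begin{itemize}
\item[(P1)] The $O_a$ are the sectors, and $|\log(N_a/N_b)|\le\epsilon(x)$. Here $\epsilon$ is a constant or a multiple of $e^{\pm x}$, and both $\epsilon$ and $\int_J\epsilon$ are bounded. Take for $\beta_a$ the product of $2\epsilon(x)$ and a cutoff in $\theta$.
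\item[(P2)] The overlaps lie in a compact region whose cover is fixed up to translation in $x$, and $|\log(N_a/N_b)|\le C$. Take fixed cutoffs.
\item[(P3)] The $O_a$ are a bounded number of subcylinders, with overlaps of length at least $c\lambda$, and $|\log(N_a/N_b)|\le C\lambda$. Take $\beta_a$ of size $O(\lambda)$, supported in the overlaps, with $\beta_a''=O(1/\lambda)$ on a set of length $O(\lambda)$.
\end{itemize}

\begin{lemma}\label{easy}
A datum is tame on $J_n$ in each of the following cases:
{\rm a)} $r=1$;
{\rm b)} it is tame on the corresponding intervals after a substitution $t\mapsto t^N$;
{\rm c)} the $g^s$ are block triangular and both diagonal data are tame on $J_n$;
{\rm d)} all $\varphi_i$ are equal.
\end{lemma}

\pf a) Write $\gamma=t^ae^{b(t)}$. The function $h=\re(b\log t/2\pi i)-a\theta x/2\pi$ is harmonic, is $O(x)$ for bounded $\theta$, and increases by $\log|\gamma(t)|$ in one turn. Take $N_n=|X(e^0)|e^{h-n\re\varphi}$.

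b) Take the maximum over the preimages of $t$.

c) Write $X=(X',X'')$, where $X'$ is a section of the first diagonal datum. On sector $s$ take $\max(e^{Kx}N'(X'),N''(X''^{\,s}))$. On overlaps these norms differ by a factor $1+O(e^{(C-K)x})$. For large $K$ apply (P1).

d) After a substitution, $\gamma$ preserves a complete flag. There is no restriction on the $g^s$, so all bases may be taken compatible with this flag. Apply a), b) and c). \fp

Call a pure datum of degree $\alpha$ \emph{critically tame} if it is tame on $|x-\lambda/\alpha|\le\varepsilon\lambda$ for some $\varepsilon>0$.

\begin{lemma}\label{levels}
If all pure data are critically tame, then all data are tame. The same implication holds within the class of constant data.
\end{lemma}

\pf The $g^s$ are block triangular with respect to the values $\varphi_i(0)$. By Lemma \ref{easy}\,c) we may assume that these values are equal. Let $B$ be the largest order of a nonzero difference $\varphi_i-\varphi_j$, and let $\varepsilon$ be small.

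For $1\le\alpha\le B+1$, delete the entries $g^s_{ij}$ with $\ord(\varphi_i-\varphi_j)<\alpha$. This leaves a block diagonal datum $\mathcal D_\alpha$. Put $x_\alpha=(\frac1{\alpha-1}-\frac\varepsilon2)\lambda$, with $x_1=\infty$. For $x\le x_\alpha$, the deleted entries have size $O(\exp(-n^c))$ in any norm within $e^{Cx}$ of $\|\cdot\|_n$. By (P1), tameness of $\mathcal D_\alpha$ on intervals in this range implies that of the original datum.

For $x\ge\lambda/\alpha$, the exponents in a block of $\mathcal D_\alpha$ differ by $O(1/n)$, so Lemma \ref{easy}\,d) applies. For $\alpha=B+1$ it applies for all $x\ge x_0$. For $x\ge\lambda/(\alpha+1)$, the exponents in a block are a common function plus $c_it^\alpha+O(1/n)$, so the hypothesis applies. Thus the datum is tame on
\[
[x_0,x_{B+1}],\qquad[\lambda/\alpha-\varepsilon\lambda,\ \lambda/\alpha+\varepsilon\lambda],\qquad[\lambda/\alpha,x_\alpha),\qquad1\le\alpha\le B .
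\]
Glue by (P3), with $x_*=x_0$. \fp

\begin{lemma}\label{const}
Constant data are tame.
\end{lemma}

\pf It suffices to treat a pure constant datum. Put $\zeta=n^{1/\alpha}t$. A bundle with constant transition matrices has a subharmonic norm $|\zeta^{A}X^0|$, for a suitable constant matrix $A$. This norm is within $e^{C(1+|\log|\zeta||)}$ of $\max|X_i^s|$. Use it on $|\zeta|<2$.

On $|\zeta|>1/2$, use such a norm for each diagonal block $\{i:c_i=c\}$, multiply it by $e^{-\re c\zeta^\alpha}$, and take the maximum over the blocks. The logarithms of the resulting sectorial norms differ by a quantity exponentially small in $|\zeta|^\alpha$, in particular by $O(1/|\zeta|)$. Apply (P1) and then (P2), with $x_*$ at $|\zeta|=1$. \fp

Let $W$ be a complex vector space, and let $\eta$ be a map to $\B(W)$ as in Lemma \ref{sector}, with $\gamma$ linear. For $Y\in W^*$ put $|Y|_{L\eta}=\max_i|Y(e_i^s)|e^{-L\re\varphi_i}$. Lemmas \ref{sector}, \ref{easy}\,b) and \ref{const} give, for large $L$, a $\gamma$-equivariant subharmonic norm $N_{L\eta}$ with
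\begin{equation}\label{residue}
\big|\log N_{L\eta}(Y)-\log|Y|_{L\eta}\big|\le C\log(1/|t|).
\end{equation}

\begin{lemma}\label{split}
Given a finite set $\mathcal V\subset\mathbb R$ and $C>0$, there are $R,\varepsilon>0$ with the following property. Let $V=\bigoplus_{v\in\mathcal V}V_v$, where some summands may be zero. Let $\xi(s)$, $|s|\le R$, be a path of gauges which locally has a fixed adapted basis and analytic weights, with derivatives within $\varepsilon$ of $\mathcal V$. If
\[
|\xi(s)(e)-\xi(0)(e)-vs|\le C\qquad(0\ne e\in V_v,\ |s|\le R),
\]
then $\xi(0)$ is split by the $V_v$.
\end{lemma}

\pf Call the element of $\mathcal V$ nearest to a derivative its level. Locally $\xi(s)(e)$ is a maximum of weights plus constants, so the level of its slope is nondecreasing in $s$. For small $\varepsilon$ and large $R$, the hypothesis forces both one-sided slopes at $0$ to have level $v$.

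Let $b$ be the adapted basis near $0$. It follows that every term of $e=\sum a_ib_i$ which attains $\xi(0)(e)$ has a weight whose derivative is of level $v$. So the leading terms of vectors from different $V_v$ involve different $b_i$. Hence $\xi(0)(\sum e_v)=\max\xi(0)(e_v)$ for $e_v\in V_v$. \fp

The next lemma, together with Lemma \ref{levels}, completes the proof of Proposition \ref{key}.

\begin{lemma}\label{pure}
Every pure datum is critically tame.
\end{lemma}

\pf We use induction on $r$. Subtracting a common exponent, we may assume that $\sum c_i=0$. We work on the universal cover of $\C^*\ni\zeta=e^{y+i\theta}$, with maps to $\B(V)$ satisfying $M(y,\theta+2\pi)(\gamma v)=M(y,\theta)(v)$.

\smallskip
{\bf First step. A model map.} Let $V_c^s$ be the span of the $e_i^s$ with $c_i=c$. The diagonal blocks of the $g^s$ identify these spaces with a single space $V_c$, on which $\gamma$ induces an automorphism $\gamma_c$. By Lemma \ref{easy}\,b) we may assume that the eigenvalues of $\gamma$ and of the $\gamma_c$ lie in $\K$.

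Write $V=\bigoplus V(a)$ according to the order $a$ of the eigenvalues of $\gamma$. Then $t^{-a}\gamma$ fixes a gauge $\xi_a$ on $V(a)$, and
\[
A(\theta)=\bigoplus_a(\xi_a+a\theta/2\pi)
\]
is equivariant and harmonic. Define $A_c$ on $V_c$ in the same way.

Put $M=A$ for $y\le-y_0$. For $y\ge y_0$, on sector $s$, put $M=\bigoplus_c(A_c(\theta)+\re c\zeta^\alpha)$ on $\bigoplus V_c^s$. For large $y_0$ these definitions agree on overlaps, since the off-diagonal blocks of $g^s$ then strictly lower the gauge. Interpolate along geodesics for $|y|\le y_0$. The map $M$ is as in Lemma \ref{exist}, with $X=\C^*$.

\smallskip
{\bf Second step. If $D_T\to\infty$, the datum is reducible.} Let $\sigma_k(\xi,\eta)$ be the sum of the $k$ largest differences $\xi_i-\eta_i$ in a common adapted basis. It is the maximum of $\xi(\omega)+\eta(\omega^*)$ over $\omega\in\Lambda^kV$ and $\omega^*\in\Lambda^kV^*$ with $\langle\omega,\omega^*\rangle=1$. So it is convex and Lipschitz. On $\Lambda^rV$, the map $M$ is a multiple of $\theta$ plus a bounded function, and $U_T$ is a harmonic function. Hence $\sigma_r(M,U_T)$ is bounded, and $\sigma_k(M,U_T)\ge-C$.

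By Lemma \ref{exist}, $d(M,U_T)\sim D_T$ at $\zeta=1$. Take a common adapted basis $b$ there, with the differences in decreasing order. Along a subsequence, for some fixed $0<k<r$, the $k$-th difference exceeds the next by $cD_T$. Let $\omega_T=b_1\wedge\dots\wedge b_k$, scaled so that $-1<M(1)(\omega_T)\le0$, and let $\omega_T^*$ be the dual basis element.

On compact sets $M$ and $U_T$ move by $O(\sqrt{D_T})$, which is much less than this gap. This has two consequences. First, $\sigma_k(M,U_T)$ is the value of $M\otimes U_T$ on the identity $\sum_Ib_I\otimes b_I^*$, and the term $\omega_T\otimes\omega_T^*$ strictly dominates the others. So, for large $T$,
\begin{equation}\label{top}
\sigma_k(M,U_T)=M(\omega_T)+U_T(\omega_T^*)\quad\text{on any given compact set.}
\end{equation}
Second, $U_T(1)(\gamma\omega_T)\le U_T(1)(\omega_T)+O(\sqrt{D_T})$ by equivariance. Expand $\gamma\omega_T$ in the $b_I$, and let $a_T$ be the coefficient of $\omega_T$. The gap gives
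\begin{equation}\label{eigen}
M(1)(\gamma\omega_T-a_T\omega_T)\le-cD_T+O(\sqrt{D_T})\to-\infty .
\end{equation}

By \eqref{eigen}, $M(\omega_T)$ changes by a constant under $\theta\mapsto\theta+2\pi$. By \eqref{top}, so does the subharmonic function $\beta_T=U_T(\omega_T^*)-\max\sigma_k(M,U_T)$. The mean of $\beta_T$ over $0\le\theta\le2\pi$ is therefore convex in $y$. It is bounded in $L^1_{\rm loc}$ by Lemma \ref{exist}\,a), so it is at least $-C(1+|y|)$. Since $M(\omega_T)+\beta_T\le0$, we obtain
\begin{equation}\label{mean}
\limsup_{T}\int_0^{2\pi}M(\omega_T)\,d\theta\le C(1+|y|).
\end{equation}

Take the ultraproduct of the $\omega_T$ coefficient by coefficient. The result is a nonzero decomposable eigenvector $\omega$ of $\gamma$, defined over the field of Laurent series with coefficients in an ultrapower of $\C$, and $M(\omega)=\lim M(\omega_T)$. Let $\omega_I^s$ be its coordinates in the basis $e^s$, and put $c_I=\sum_{i\in I}c_i$. On sector $s$, as $y\to+\infty$,
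\[
M(\omega)=e^{\alpha y}h(\theta)+O(1),\qquad h(\theta)=\max\{\re(c_Ie^{i\alpha\theta}):\omega_I^s\ne0\}.
\]
The function $h$ is periodic and $h''+\alpha^2h\ge0$. By \eqref{mean}, $\int_0^{2\pi}h\le0$. Hence $h''+\alpha^2h=0$. So on each sector a single set $I=I_s$ attains the maximum throughout.

Being a decomposable eigenvector with prescribed vanishing and nonvanishing coordinates is a constructible condition over $\K$. By the Nullstellensatz and Puiseux's theorem we may assume, after a substitution $t\mapsto t^N$, that $\omega$ is defined over $\K$. It represents a $\gamma$-invariant subspace $F$, which has a basis
\[
e_i^s+\sum_{j\notin I_s}a_{ij}e_j^s,\qquad i\in I_s .
\]
If $a_{ij}\ne0$, the maximality of $I_s$ gives $\re(c_j-c_i)e^{i\alpha\theta}\le0$ on the whole sector. We may thus replace the $e_i^s$, $i\in I_s$, by these vectors. This gives a Stokes datum with the same bundle, changes $\|\cdot\|_n$ by $e^{O(x)}$, and makes the $g^s$ block triangular.

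The block of $g^s$ on $F$ is invertible, so its nonzero entries contain a matching of $I_s$ with $I_{s-1}$. Along it $\re(c\,e^{i\alpha\theta_s})$ does not increase, and the two sums are equal. So the matched numbers $c_i$ are equal, and after renumbering $I_s$ does not depend on $s$. The induction hypothesis and Lemma \ref{easy}\,c) settle this case.

From now on we assume that $D_T\not\to\infty$. Lemma \ref{exist} gives a harmonic map $U$ at bounded distance from $M$.

\smallskip
{\bf Third step. The ends of $U$.} For large $y$, the map $M$ is uniformly Lipschitz in the coordinate $\zeta^\alpha$, and by (H2) so is $U$. The forms of $U$ divided by $d(\zeta^\alpha)$ are thus bounded. Their symmetric functions are single-valued, so they have limits as $y\to\infty$.

Apply Lemma \ref{split} to segments in the $\zeta^\alpha$-plane, in a direction along which the distinct functions $\re c\zeta^\alpha$ have distinct slopes. Almost all such segments consist of regular points. By continuity, for large $y$ and on each sector,
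\[
U=\bigoplus_c(U_c+\re c\zeta^\alpha).
\]
Here $U_c$ is an equivariant harmonic map to $\B(V_c)$ at bounded distance from $A_c$. It does not depend on the sector, because it is induced by $U$ on a quotient of the filtration common to adjacent sectors.

Now consider $U_c$ for $y\to+\infty$, and $U$ itself for $y\to-\infty$. The forms divided by $d\zeta/\zeta$ are bounded and have limits. Lemma \ref{split}, applied along the lines $y=\rm const$, splits these maps according to the orders $a$. Subtracting $a\theta/2\pi$ from a summand leaves a harmonic map $Z$ at bounded distance from $\xi_a$, equivariant under $t^{-a}\gamma_c$ or $t^{-a}\gamma$.

The function $d^2(Z,\xi_a)$ is bounded and periodic, so $Z$ has finite energy on the end by (H2). The limits of its forms are therefore zero, and the forms decay exponentially in $|y|$. Hence $Z$ converges to a fixed gauge, near which (G3) applies.

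To sum up, on each end and each sector there is a basis $b$ of $V$ in which
\begin{equation}\label{ends}
U=\big(\text{the gauge with weights }\re c_i\zeta^\alpha+a_i\theta/2\pi+\xi_i\big)+\eta .
\end{equation}
The terms $\re c_i\zeta^\alpha$ are absent when $y\to-\infty$. The map $\eta$ is harmonic and tends to $0$. It takes values in $\prod\B(W)$, where $W$ runs over the $\C$-spans of the $b_i$ with equal $(c_i,a_i,\xi_i)$, and it is equivariant under a constant matrix $\bar\gamma$.

\smallskip
{\bf Fourth step. The norm.} Define $L$ by $ne^{-\alpha L}=L$ and put $t=e^{-L}\zeta$. Then
\[
L\sim\lambda/\alpha,\qquad x=L-y,\qquad nc_it^\alpha=Lc_i\zeta^\alpha .
\]
It suffices to find a subharmonic norm on $|y|\le\varepsilon L$ within $e^{O(L)}$ of $\|\cdot\|_n$.

For a basis $b$ adapted to $U(\zeta)$ put $|X|_U=\max_i|X(b_i)|e^{-LU(\zeta)(b_i)}$. On compact subsets of $\C^*$ we have $|a(t)|\asymp e^{-L\ord a}$ for each nonzero $a\in\K$. So, as long as finitely many bases are used, $|X|_U$ is well defined there up to bounded factors. It is within $e^{O(L)}$ of $\|X\|_n$.

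Near a point $\zeta_0$ write $U=\xi+\eta$ as in (G3), and put $Y_i=X(b_i)e^{-L\xi_i}$. Then $|X|_U=|Y|_{L\eta}$. Apply \eqref{residue} in the variable $\zeta-\zeta_0$. For large $K$,
\[
\max\Big(|\zeta-\zeta_0|^KN_{L\eta}(Y),\ e^{-KL}\max_i|Y_i|\Big)
\]
is a subharmonic norm on a fixed disc about $\zeta_0$, since the second term dominates near the center. It is within $e^{O(L)}$ of $|X|_U$ on the disc, and within bounded factors of it on compact subsets of the punctured disc.

On an end use \eqref{ends} and put $Y_i=X(b_i)e^{-h_i}$, where $h_i$ is holomorphic and
\[
\re h_i=L\re c_i\zeta^\alpha+x\,(a_i\theta/2\pi+\xi_i).
\]
The right-hand side is harmonic, and its first term is again omitted when $y\to-\infty$. On each sector take the norm $N_{L\eta}(Y)$ given by \eqref{residue} in the variable $\zeta^{\mp1}$.

We compare these norms on $y_1\le|y|\le L/2$. Between adjacent sectors, $Y$ changes by the identity plus entries of size $\exp(CL-cLe^{\alpha y})$ if $y>0$, and does not change if $y<0$. After a full turn, the factor $t^{a_i}$ in the monodromy is cancelled by the change in $h_i$. By (G3), $Y$ then changes by $\bar\gamma$, by a unimodular scalar on each $W$, and by a factor $1+O(e^{-cL})$. The first two changes preserve the norm.

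Finally, $N_{L\eta}(Y)$ is within $\exp(C|y|+L\sup|\eta|)$ of $\max|Y_i|$. For $y_1$ large and $\varepsilon$ small, the sectorial norms therefore differ by $1+O(e^{-cL})$ on $y_1\le|y|\le\varepsilon L$. By (P1), with $x_*$ at $|y|=y_1$, we get a subharmonic norm there. It is within $e^{O(L)}$ of $\|\cdot\|_n$, and within bounded factors of $|\cdot|_U$ for bounded $y$.

Cover $|y|\le y_1+1$ by finitely many of the discs above. From each disc, and from the two ends, remove small closed discs about the other centers. On all overlaps the norms are now comparable to $|\cdot|_U$, and (P2) finishes the proof. \fp

\section{Proof of main results and other consequences}

\noindent{\bf Proof of Theorem \ref{main}.} Let $E\ni\infty$ serve for all the $f_j$, and put $X=\overline\C\setminus E$. Let $\mathcal F$ be the field of meromorphic functions on the universal cover of $X$ generated over $\C(z)$ by all branches of the $f_j$. Give it the trivial valuation. Its elements have Puiseux expansions at the punctures, so those fixed by $\pi_1(X)$ are rational. The group acts semilinearly on $V=\mathcal F^{m+1}$.

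Regard ${\bf f}$ as the element of $V$ equal to the given germ on a component $H$ of the preimage of $\{|z|>e^{T_0}\}$. An invariant subspace of $V$ has a basis of rational vectors, namely its reduced echelon basis. By the independence of $1,f_1,\dots,f_m$,
\begin{equation}\label{stable}
\text{no proper invariant subspace of $V$ contains ${\bf f}$.}
\end{equation}

\smallskip
{\bf First step. The harmonic map.} Let $\varepsilon_0,\dots,\varepsilon_m$ be the standard basis. Let $\kappa$ be the gauge with adapted basis ${\bf f},\varepsilon_1,\dots,\varepsilon_m$ and weights $\kappa_0,\dots,\kappa_m$. Put $M=(\log|z|-T_0)\kappa$ on $H$, extend it equivariantly to the translates of $H$, and put $M=0$ elsewhere. We claim that $D_T\not\to\infty$ in Lemma \ref{exist}.

Suppose otherwise. Let $\eta$ be a value of $U_T$ on one turn of $\partial H$. In a basis adapted to $\eta$ and $\kappa$, let the weights be $\eta_0\le\dots\le\eta_m$ and $\kappa_0',\dots,\kappa_m'$. The sum of the weights of $U_T$ is harmonic and vanishes on the boundary. So $\sum\eta_i=0$ and $\eta_m-\eta_0\ge cD_T$. Summation by parts gives
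\[
\sum_i\eta_i\kappa_i'=-\sum_{l=0}^{m-1}(\eta_{l+1}-\eta_l)(\kappa_0'+\dots+\kappa_l').
\]
The generators of $\pi_1(X)$ move $\eta$ by $O(\sqrt{D_T})$. If $\eta_{l+1}-\eta_l>C\sqrt{D_T}$, the span of the first $l+1$ basis vectors is therefore invariant. The only basis vector of negative $\kappa$-weight is a multiple of ${\bf f}$. By \eqref{stable} it is not among them, so $\kappa_0'+\dots+\kappa_l'\ge1$. Consequently $\sum\eta_i\kappa'_i\le-cD_T+O(\sqrt{D_T})<0$, and
\[
d(\eta,(T-T_0)\kappa)>(T-T_0)\,d(0,\kappa).
\]
Integrating along rays, we find that $U_T$ has more energy on $T_0\le\log|z|\le T$ than $M$ has on all of $X_T$. This contradicts minimality. So there is an equivariant harmonic map $U$ at bounded distance from $M$.

\smallskip
{\bf Second step. The surface and the matrix $S$.} Near each finite point $U$ is bounded and Lemma \ref{sector} applies. For large $|z|$ in $H$, the flag of $U$ refines that of $\kappa$. So $U$ is split by $\mathcal F{\bf f}$ and the spans of the $\varepsilon_j$ with equal $k_j$. Lemma \ref{sector} applies to each summand after subtracting $\kappa_j\log|z|$.

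By compactness, finitely many sectors cover the complement of a finite set $\Sigma\supset E$. On each of them $U$ has an adapted basis $e_0,\dots,e_m$ of vector functions of $z$, with harmonic weights $u_0,\dots,u_m$. Enlarge $\Sigma$ so that these bases are holomorphic and pointwise independent.

The germs of the $u_i$ form a finite covering of $\overline\C\setminus\Sigma$. Let $\RS$ be its compactification. The resulting function $u$ is bounded, hence harmonic, over the finite points. The sum of $u$ over the sheets of one component of $\RS$ is harmonic in $\C$. So the numbers $\kappa_j$ belonging to that component add up to zero. Only the full collection has this property. Hence $\RS$ is connected, has $m+1$ sheets, and is a Nuttall surface.

On a component of the overlap of two sectors, label both bases by the sheets and write $e_i'=\sum g_{ij}e_j$. If $g_{ij}\ne0$, then $u_j\le u_i$ there. For $j\ne i$ the inequality is strict, by the maximum principle. So $g$ is triangular, and the functions $g_{ii}$ define a line bundle on $\RS\setminus\pi^{-1}(\Sigma)$.

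Near a puncture, after a substitution $t\mapsto t^N$, this bundle is a datum of rank one. The proof of Lemma \ref{easy}\,a) gives it a flat metric with polynomial bounds, and the geometric mean over the deck group descends. Hence there is a nowhere vanishing local section with modulus between $|t|^C$ and $|t|^{-C}$. Use these sections to extend the bundle to $\RS$. Choose a nonzero meromorphic section $(\sigma_i)$ of the extension, add the projections of its zeros and poles to $\Sigma$, and put $S_i=e_i/\sigma_i$. On overlaps,
\begin{equation}\label{trans}
S_i'=S_i+\sum_{j:\,u_j<u_i}\tilde g_{ij}S_j .
\end{equation}
For the discs $O$ take discs that are relatively compact in the sectors minus $\Sigma$.

The line of smallest weight is locally constant over $\{u(z^{(0)})<u(z^{(1)})\}$. It equals $\mathcal F{\bf f}$ on the component of the preimage of $\Omega\setminus E$ which contains the far part of $H$. A deck transformation preserving this component preserves the line, and so fixes ${\bf f}$. This proves the last sentence of the theorem.

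\smallskip
{\bf Third step. Compactness.} Let $\|{\bf a}_n\|(z)$ be the maximum of $|e_i\cdot{\bf a}_n|e^{-nu_i}$ over $i$ and over the sectors containing $z$.

Fix a point of $\Sigma$ with local coordinate $t$, and apply Lemma \ref{sector} there. After a further substitution $t\mapsto t^N$, the entries of the bases lie in $\K$, and we have a Stokes datum with $\gamma=1$. The functions $e_i^s\cdot{\bf a}_n$ form a holomorphic section $X$ of its bundle. At $\infty$ we use $z^{-n\kappa_i}e_i^s\cdot{\bf a}_n$ instead. In both cases $\|X\|_n$ is within $|t|^{\pm C}$ of $\|{\bf a}_n\|$. Also $X$ has at $t=0$ a pole of order at most $C$, independently of $n$. At $\infty$ this is where the definition of a type I vector is used.

Let $N_n$ be the norm of Proposition \ref{key}. For a large $K$ independent of $n$, the subharmonic function $\log N_n(X)+K\log|t|$ tends to $-\infty$ at $t=0$. The maximum principle gives constants $\delta,K,C$, independent of $n$, with
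\begin{equation}\label{apriori}
\|{\bf a}_n\|\le C|t|^{-K}\max_{|t|=\delta}\|{\bf a}_n\|,\qquad0<|t|\le\delta .
\end{equation}

Scale ${\bf a}_n$ so that the supremum of $\|{\bf a}_n\|$ outside the discs $|t|<\delta$ is $1$. On each sector let $g_i$ be holomorphic with $\re g_i=u_i$. By \eqref{apriori} the functions
\[
F_{n,i}=(S_i\cdot{\bf a}_n)\,e^{-ng_i}
\]
form a normal family off $\Sigma$. By the scaling, no limit vanishes identically. By \eqref{trans}, on overlaps $F_{n,i}'=e^{n(g_i-g_i')}F_{n,i}+o(1)$, and the factors $e^{n(g_i-g_i')}$ are unimodular constants.

Pass to a subsequence along which these constants converge too. The limit is a nonzero multivalued function on $\RS$ with a unitary character. By \eqref{apriori} it is meromorphic, with poles bounded by a fixed divisor $\Delta$ over $\Sigma$. Enlarge $\Delta$ so that its degree exceeds twice the genus of $\RS$.

By Riemann--Roch, the spaces of such functions have constant dimension, so they depend continuously on the character. For the character of $e^{-ng}$ the space is $e^{-ng}L_n(\Delta)$. Thus every subsequence has a further subsequence along which the distance from $(F_{n,i})$ to $e^{-ng}L_n(\Delta)$ tends to zero, in a metric of locally uniform convergence. So this distance tends to zero along the whole sequence, which is \eqref{I}. Since $\RS$ is connected and the limits are nonzero, $\chi_n$ is normalized.

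For type II, use the coordinates of ${\bf q}_n$ in the bases $e$. They form a section of the dual datum, whose exponents are $-\varphi_i$. The identity
\[
{\bf q}_n=Q_n{\bf f}-\sum_{j=1}^m(Q_nf_j-P_{n,j})\,\varepsilon_j
\]
shows that, after multiplication by $z^{n\kappa_i}$, they have poles of bounded order at $\infty$. The same argument with $-u$ in place of $u$ gives \eqref{II}. \fp

\noindent{\bf Proof of Corollary \ref{defect}.} Near $\infty$, the function $\Phi=e^{g(z^{(0)})}$ is single-valued and has a zero of order $|{\bf k}|$. So $({\bf f}\cdot{\bf a}_n)\Phi^{-n}$ and $Q_n\Phi^n$ are holomorphic in a fixed neighborhood of $\infty$.

By Theorem \ref{main} they are bounded on a large circle and have only nonzero limits there. For $Q_n$, note that in ${\bf q}_n=\sum_j({\bf q}_n\cdot S_j^*)S_j$ the term of $z^{(0)}$ dominates and has a nonzero first component. If the orders at $\infty$ tended to infinity along a subsequence, Schwarz's lemma would give a zero limit. Apply this to vectors with the largest defect for each $n$. That defect is finite, because $1,f_1,\dots,f_m$ are independent. \fp

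\noindent{\bf Proof of Corollary \ref{zeros}.} The set $\C\setminus\Gamma$ has finitely many components. Let $G$ be one of them, and label the sheets over $G$ by increasing $u$. Write $\varepsilon_i=\sum_jc_jS_j$, and let $j$ be the largest index with $c_j\not\equiv0$. By \eqref{trans}, neither $j$ nor $c_j$ depends on the sector. The function $c_j$ has finitely many zeros, and its modulus lies between $|t|^C$ and $|t|^{-C}$ near $\Sigma$. By \eqref{I},
\[
a_{n,i}\,e^{-ng_j}=c_j\,\chi_n(z^{(j)})\,e^{-ng_j}+o(1)\quad\text{in }G\setminus\Sigma .
\]
The left-hand side is holomorphic near the points of $G\cap\Sigma$, so convergence of subsequences extends to them. Each limit is nonzero and has at most $\deg\Delta+C$ zeros in $G$. Hurwitz's theorem gives the claim. For the components of ${\bf q}_n$, use \eqref{II} and the smallest $j$ for which the corresponding component of $S_j$ is not identically zero. \fp

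\noindent{\bf Proof of Corollary \ref{conv}.} For $Q_n$, the term of $z^{(0)}$ dominates in all of $\Omega$, so the preceding argument applies in $\Omega$. It gives
\[
|Q_n(z)|\ge c\,e^{-nu(z^{(0)})}\prod_l|z-z_{n,l}|,\qquad z\in\mathcal K,
\]
where the $z_{n,l}$ are the at most $N$ zeros of $Q_n$ in a fixed compact neighborhood of $\mathcal K$.

The linear form $(v_0,\dots,v_m)\mapsto v_0f_j-v_j$ annihilates ${\bf f}$, and hence the dominant term of ${\bf q}_n$. By \eqref{II}, $|Q_nf_j-P_{n,j}|\le Ce^{-nu(z^{(1)})}$ on $\mathcal K$. Divide this estimate by the previous one. \fp

\end{document}
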